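\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm d}
\renewcommand{\i}{\mathrm i}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\e}{\mathrm e}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Biorthogonal measures, polymers, and the Dyson singularity\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constant factors, the integrated density of states $N(E)$ near zero energy for a random hopping operator on the honeycomb lattice with Gamma distributed bonds. At the critical value of the hopping amplitude we prove that $N(E)\asymp|\log E|^{-5}$, which is a two-dimensional counterpart of Dyson's singularity. Below the critical value we prove that $N(E)\asymp E^{\lambda}$, with an explicit exponent $\lambda$. We also find the leading constants for the smallest positive eigenvalue and for the maximal free energy of the Log Gamma polymer in both regimes, where only orders of magnitude were known. The sharp power law is obtained by turning the signed biorthogonal measure of the polymer into a sequence of positive biorthogonal ensembles.
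\end{abstract}

\section{Introduction}

We study the spectrum near zero of a random hopping operator on a two-dimensional bipartite lattice. The spectrum of such an operator is symmetric, and disorder causes eigenvalues to accumulate at its centre. In dimension one, Dyson \cite{Dyson} found that the number $N(E)$ of eigenvalues in $(0,E]$ per unit length behaves like $|\log E|^{-2}$; see \cite{KV1} for a proof under general assumptions. In dimension two, physicists have made several predictions. Gade \cite{Gade} predicted a singularity stronger than any power in the critical phase of these models. Motrunich, Damle, and Huse \cite{MDH} revised its form. They also predicted a power law with a continuously varying exponent in the adjacent localized phase, caused by rare string-shaped regions of the disorder (a Griffiths effect). We are not aware of a two-dimensional model for which the order of the singularity has been established rigorously.

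The closest rigorous results concern a single eigenvalue. Kotowski and Vir\'ag \cite{KV2} introduced a honeycomb operator whose inverse consists of Log Gamma polymer partition functions, and proved Tracy-Widom fluctuations for its smallest positive eigenvalue $E_L$ in a box of side $L$, in one range of the parameter. Barraquand, Corwin, and Dimitrov \cite{BCD2} showed that there is a phase transition: $-\log E_L$ is of order $L$, $L^{1/3}(\log L)^{2/3}$, or $\log L$. In the last two cases their upper and lower bounds do not match. In this paper we find the order of $N(E)$ for this operator at the transition and on its whole localized side, and we close both gaps for $E_L$.

\medskip

Fix $\theta,\tau>0$, and let $g_v$, $v\in\Z^2$, be independent with density $x^{\theta-1}\e^{-x}/\Gamma(\theta)$ on $(0,\infty)$. Define
\begin{equation}\label{def:A}
(A\varphi)(v)=g_v\varphi(v)-\tau\varphi(v-e_1)-\tau\varphi(v-e_2),\qquad
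H_L=\begin{pmatrix}0&A_L\\A_L^T&0\end{pmatrix},
\end{equation}
where $A_L$ is the restriction of $A$ to $\Lambda_L=\{1,\ldots,L\}^2$. Up to a diagonal change of signs, $H_L$ is the adjacency matrix of a rhombus of the honeycomb lattice, with weights $g_v$ on the edges of one direction and weight $\tau$ on the others. The operator of \cite{KV2,BCD2} corresponds to $\tau=1$. The positive eigenvalues of $H_L$ are the singular values of $A_L$, and the integrated density of states is
\[
N(E)=\lim_{L\to\infty}L^{-2}\,\E\,\#\{\text{singular values of $A_L$ in }(0,E]\}.
\]
The limit exists, because cutting $\Lambda_L$ into large squares is a perturbation whose rank is a small fraction of $L^2$. With $\Psi=\Gamma'/\Gamma$, we set
\begin{equation}\label{def:kappa}
\tau_c=\e^{\Psi(\theta/2)},\qquad \sigma=\big(-\Psi''(\theta/2)\big)^{1/3},\qquad
\kappa(p)=p\log\tau+\log\frac{\Gamma\big(\frac{\theta-p}2\big)}{\Gamma\big(\frac{\theta+p}2\big)},\quad 0\le p<\theta.
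\end{equation}
The function $\kappa$ is strictly convex, it tends to $+\infty$ as $p\to\theta$, and
\begin{equation}\label{eq:Taylor}
\kappa(p)=p\log(\tau/\tau_c)+\sigma^3p^3/24+O(p^5),\qquad p\to0.
\end{equation}
For $\tau<\tau_c$ it therefore has a unique zero $\lambda\in(0,\theta)$. Our first result is the following.

\begin{theorem}\label{thm:DOS}
Let $\theta>0$. There are constants $c,C>0$, depending on $\theta$ and $\tau$, such that the following holds for $0<E<1/2$.
\begin{enumerate}
\item If $\tau=\tau_c$, then
\[
\frac{c}{|\log E|^5}\le N(E)\le \frac{C}{|\log E|^5}.
\]
\item If $\tau<\tau_c$, then
\[
cE^\lambda\le N(E)\le CE^\lambda,\qquad\text{where}\quad \tau^\lambda\,\Gamma\Big(\frac{\theta-\lambda}2\Big)=\Gamma\Big(\frac{\theta+\lambda}2\Big),\quad\lambda\in(0,\theta).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{eq:Taylor}, $\lambda^2\sim24\sigma^{-3}\log(\tau_c/\tau)$ as $\tau\uparrow\tau_c$. The ratio $N(E)/E$ diverges as $E\to0$ exactly when $(\theta-1)/2<\tau\le\tau_c$. The exponent $5$ has a simple explanation in the string picture of \cite{MDH}. A critical string with free energy $x=|\log E|$ has length $x^3$ and width $x^2$, so that there is room for one of them in each area $x^5$. The difficulty is to show that this count is correct for singular values, even though much longer strings have much larger free energies.
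\end{remark}

\begin{remark}
Theorem \ref{thm:DOS} says nothing about $\tau>\tau_c$, where Gade's singularity is expected and remains open. We also do not prove that the normalized quantities converge as $E\to0$.
\end{remark}

Put $\omega_v=\tau/g_v$ and define the Log Gamma polymer partition functions \cite{Sep}
\begin{equation}\label{def:Y}
Y(u,v)=\sum_{\pi:u\nearrow v}\ \prod_{z\in\pi}\omega_z,\qquad Y_{m,n}=Y\big((1,1),(m,n)\big).
\end{equation}
The sum is over up-right lattice paths, with both endpoints included, and it is $0$ if there is no such path. As observed in \cite{KV2}, the $(v,u)$ entry of $\tau A_L^{-1}$ is $Y(u,v)$. Let $E_L$ be the smallest positive eigenvalue of $H_L$, and let $F_L=\max_{u,v\in\Lambda_L}\log Y(u,v)$ be the maximal free energy studied in \cite{BCD2}.

\begin{theorem}\label{thm:finite}
Let $\theta>0$.
\begin{enumerate}
\end{enumerate}
\end{theorem}
\vspace{-\baselineskip}
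\begin{enumerate}\itshape
\item If $\tau=\tau_c$, then $F_L$ and $-\log E_L$, divided by $L^{1/3}(\log L)^{2/3}$, converge in probability to $4^{-2/3}\sigma$.
\item If $\tau<\tau_c$, then the sequences $F_L-\frac2\lambda\log L$ and $-\log E_L-\frac2\lambda\log L$ are tight.
\end{enumerate}

To obtain a power law without logarithmic corrections, we need the moments $\E Y_{m,n}^p$ to a higher precision than their exponential growth rate, which was found in \cite{GS}. Here we use the main idea of Cafasso and Claeys \cite{CC}. They showed that the Laplace transform of the partition function is the average of $\prod_i(1+s\e^{x_i})^{-1}$ under a signed $n$-point biorthogonal measure, which is determined by one function $W$. Wishart ensembles belong to the same class, with rational $W$. A signed measure does not yield inequalities by itself. We observe, however, that this particular average does not change when one adds particles attached to the integer translates of the zeros of $W$. For rational approximations of $W$, the enlarged measure is positive.

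To state the result, let $m>n\ge2$, let $a_1,\ldots,a_n\in[0,\min\{\theta,1\}/4)$ be distinct, and let $Z^{\vec a}_{m,n}$ be $Y_{m,n}$ with $\tau=1$ and with $\theta$ replaced by $\theta-a_i$ in row $i$. For $K\in\mathbb N$, consider a square array of size $J=mnK$. Its rows are labelled by the numbers $a_i-k$ with $1\le i\le n$ and $0\le k<mK$. Its columns are labelled by the numbers $\theta+l$ with $0\le l<nK$, each repeated $m$ times. The entries are independent exponential variables, with rate equal to the column label minus the row label. Let $x_1\ge\cdots\ge x_J>0$ be the Robinson-Schensted-Knuth shape of the array, so that $x_1+\cdots+x_k$ is the largest total weight of $k$ disjoint up-right paths.

\begin{theorem}\label{thm:rep}
Let $\xi_1,\xi_2,\ldots$ be independent standard exponential variables, independent of the array, and let $b_K=n\log(mK)+m\log(nK)$. As $K\to\infty$,
\[
\sum_{i=1}^J\xi_i\,\e^{x_i-b_K}\longrightarrow Z^{\vec a}_{m,n}\qquad\text{in distribution.}
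\]
\end{theorem}

\begin{remark}
The $x_i$ are distributed as the eigenvalues of a generalized complex Wishart matrix \cite{BP,DW}. Theorem \ref{thm:rep} is close in spirit to the relation between the KPZ equation and the Airy point process \cite{BG}, and to the Fredholm determinant formulas derived from periodic Schur measures in \cite{IMS}. Arrays with linearly growing rates appear in \cite{Joh}. Our proof needs only row operations on a finite determinant.
\end{remark}

\paragraph{Outline.} In Section \ref{sec:bio} we prove Theorem \ref{thm:rep} and derive moment bounds. Section \ref{sec:Griffiths} treats $\tau<\tau_c$. Section \ref{sec:critical} treats $\tau=\tau_c$; there the input from the determinantal structure is the known Tracy-Widom limit. Theorem \ref{thm:finite} is proved in Section \ref{sec:finite}.

Throughout, $c$ and $C$ are positive constants which may change from line to line. For $v\in\Z^2$ we write $|v|=|v_1|+|v_2|$, $t(v)=v_1+v_2$, and $y(v)=v_1-v_2$. The level sets of $t$ are called layers. For sets of sites $U,V$, we denote by $Y(U,V)$ the sum and by $Y^*(U,V)$ the maximum of $Y(u,v)$ over $u\in U$, $v\in V$.

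\section{Biorthogonal measures and moments}\label{sec:bio}

\subsection{From the signed measure to positive ensembles}

For a function $W$ with simple zeros at $a_1,\ldots,a_n$ and for $s>0$, define
\[
D_s[W]=\det\left(\frac1{2\pi\i}\int_{-\frac12+\i\R}\frac{\pi s^{v-a_i}}{\sin\pi(a_i-v)}\,\frac{W(v)}{W'(a_j)(v-a_j)}\,\d v\right)_{i,j=1}^n.
\]
Suppose that $\psi_a$, for $a$ a zero of $W$, is a function with
\begin{equation}\label{eq:psi}
\int_\R\e^{vx}\psi_a(x)\,\d x=\frac{W(v)}{W'(a)(v-a)},\qquad\Re v<\theta.
\end{equation}
The Mellin-Barnes integral for $(1+s\e^x)^{-1}$ then gives
\begin{equation}\label{eq:D}
D_s[W]=\det\left(\int_\R\frac{\e^{a_ix}\psi_{a_j}(x)}{1+s\e^x}\,\d x\right)_{i,j=1}^n.
\end{equation}
In this notation, \cite[Theorem 1.7 and Corollary 5.2]{CC}, which build on \cite{BCR}, state that
\begin{equation}\label{eq:CC}
\E\exp\big(-sZ^{\vec a}_{m,n}\big)=D_s[W],\qquad W(v)=\frac{\Gamma(\theta-v)^m}{\prod_{i=1}^n\Gamma(v-a_i)}.
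\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
Let $\mathcal A$ be the set of row labels. By \cite{BP,DW}, the density of $(x_1,\ldots,x_J)$ is proportional to $\det(\e^{ax_k})_{a\in\mathcal A,k\le J}\det(h_j(x_k))_{j,k\le J}$, where the $h_j$ are the functions $x^r\e^{-(\theta+l)x}1_{x>0}$ with $0\le r<m$ and $0\le l<nK$. Put
\[
W_K(v)=\frac{\prod_{a\in\mathcal A}(v-a)}{\prod_{l=0}^{nK-1}(\theta+l-v)^m}.
\]
For $a\in\mathcal A$, partial fractions give a function $\psi_a$ in the span of the $h_j$ which satisfies \eqref{eq:psi} with $W_K$ in place of $W$. In particular $\int\e^{ax}\psi_{a'}(x)\d x=\delta_{aa'}$. Andr\'eief's identity yields
\[
\E\exp\Big(-s\sum_i\xi_i\e^{x_i}\Big)=\E\prod_{i=1}^J\frac1{1+s\e^{x_i}}=\det\left(\int_\R\frac{\e^{ax}\psi_{a'}(x)}{1+s\e^x}\,\d x\right)_{a,a'\in\mathcal A}.
\]
For $k=mK-1,\ldots,1$, in this order, we add $s$ times row $a_i-k+1$ to row $a_i-k$. This cancels the denominator, and by biorthogonality row $a_i-k$ becomes a row of the identity matrix. Only the minor indexed by $a_1,\ldots,a_n$ remains. By \eqref{eq:D}, it equals $D_s[W_K]$.

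Next, $D_{s\e^{-b_K}}[W_K]=D_s[\widetilde W_K]$ with $\widetilde W_K(v)=c_K\e^{-b_Kv}W_K(v)$, for any constant $c_K\neq0$, since the two matrices are conjugate. We have
\begin{equation}\label{eq:WK}
W_K(v)=W(v)\,\frac{\prod_{i=1}^n\Gamma(v-a_i+mK)}{\Gamma(\theta-v+nK)^m},
\end{equation}
so we can choose $c_K$ such that $\widetilde W_K\to W$ locally uniformly in $\Re v<\theta$.

It remains to dominate the integrands. A real zero or pole at distance $d$ from $-\frac12$ contributes a factor $(1+\eta^2/d^2)^{\pm1/2}$ to $|W_K(-\frac12+\i\eta)/W_K(-\frac12)|$. The $r$-th nearest zero is at distance $r/n+O(1)$, and the $r$-th nearest pole is at distance $r/m+O(1)$. Since $m>n$, all but a bounded number of zeros are paired with a closer pole. Hence $|\widetilde W_K(-\frac12+\i\eta)|\le C(1+|\eta|)^C$ uniformly in $K$. The reciprocal of the sine decays exponentially, so $D_s[\widetilde W_K]\to D_s[W]$. By \eqref{eq:CC}, the Laplace transforms converge.
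\end{proof}

\subsection{Moment bounds}

The following lemma is a version for moments of the van den Berg-Kesten inequality \cite{BK}. We will use it here and in Section \ref{sec:critical}.

\begin{lemma}\label{lem:BK}
Let $w=(w_v)$ be a finite family of independent positive random variables, and let $w^{(1)},\ldots,w^{(k)}$ be independent copies of it. Write $w(\pi)=\prod_{v\in\pi}w_v$, and let $\mathcal T$ be a set of $k$-tuples $(\pi_1,\ldots,\pi_k)$ of pairwise disjoint sets of indices. For $0<p\le1$,
\[
\E\Big(\sum_{\mathcal T}\prod_{i=1}^kw(\pi_i)\Big)^p\le\E\Big(\sum_{\mathcal T}\prod_{i=1}^kw^{(i)}(\pi_i)\Big)^p.
\]
If both sums are replaced by maxima, the inequality holds for every $p>0$.
\end{lemma}
\begin{proof}
We pass to the copies one index $v$ at a time, conditionally on all other variables. By disjointness, the sum changes from $P+(\sum_iQ_i)w_v$ to $P+\sum_iQ_iw_v^{(i)}$, with $P,Q_i\ge0$. The second expression is a convex combination of variables distributed as the first, and $x^p$ is concave. The maximum changes from $\max\{P,Q_{j}w_v\}$, where $Q_j=\max_iQ_i$, to something which is at least $\max\{P,Q_jw_v^{(j)}\}$.
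\end{proof}

The one-point function of the ensembles in Theorem \ref{thm:rep} leads to the quantities
\begin{equation}\label{def:mu}
\mu_{m,n}(p)=\frac{\tau^{-p}}{2\pi p}\int_\R X_p(\eta)^m\,\overline{X_p(\eta)}^{\,n}\,\d\eta,\qquad
X_p(\eta)=\tau^p\,\frac{\Gamma\big(\frac{\theta-p}2-\i\eta\big)}{\Gamma\big(\frac{\theta+p}2-\i\eta\big)}.
\end{equation}
Since $|X_p(\eta)|=O(|\eta|^{-p})$, they are defined for $(m+n)p>1$. They are real and symmetric in $m,n$. The product formula for the Gamma function shows that, locally uniformly in $p\in(0,\theta)$,
\begin{equation}\label{eq:Xbound}
|X_p(\eta)|^2=\e^{2\kappa(p)}\prod_{k\ge0}\frac{1+\eta^2/(\frac{\theta+p}2+k)^2}{1+\eta^2/(\frac{\theta-p}2+k)^2}\le\e^{2\kappa(p)}\big(1-c\min\{\eta^2,1\}\big).
\end{equation}

\begin{proposition}\label{prop:lower}
Let $m>n\ge2$, $0<p<\theta$, and $p/2\le q\le p$. If $(m+n)q>1$ and $\mu_{m,n}(q)<1/2$, then
\[
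\E Y_{m,n}^p\ge\Gamma(1+p)\big(\mu_{m,n}(p)-2\mu_{m,n}(q)\big).
\]
\end{proposition}
\begin{proof}
Take $\vec a$ close to $0$. Set $\tilde x_i=x_i-b_K+(m+n-1)\log\tau$ and $M_K(p)=\E\sum_i\e^{p\tilde x_i}$. The one-point function of the $x_i$ is $\sum_{a\in\mathcal A}\e^{ax}\psi_a(x)$, so by \eqref{eq:psi},
\[
M_K(p)=\frac{\tau^{(m+n-1)p}\e^{-pb_K}}{p}\sum_{a\in\mathcal A}\frac{W_K(a+p)}{W_K'(a)}=\frac{\tau^{(m+n-1)p}\e^{-pb_K}}{2\pi\i p}\oint\frac{W_K(u+p)}{W_K(u)}\,\d u.
\]
We integrate over the rectangle bounded by $\Re u=\frac{\theta-p}2$, $\Re u=-2mK$, and $\Im u=\pm K$. On the last three sides, the integrand is a product of $O(K)$ factors $1+O(1/K)$. These sides contribute $O(K^{1-(m+n)p})$. On the first side, \eqref{eq:WK} shows that $\e^{-pb_K}W_K(u+p)/W_K(u)$ equals $W(u+p)/W(u)$ times a factor which is bounded and tends to $1$. Therefore $M_K(p)$ converges to
\[
M(p)=\frac{\tau^{(m+n-1)p}}{2\pi\i p}\int_{\frac{\theta-p}2+\i\R}\frac{W(u+p)}{W(u)}\,\d u,
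\]
and $M(p)\to\mu_{m,n}(p)$ as $\vec a\to0$. The same is true for $q$, and for a fixed exponent $p'\in(p,\theta)$. We may thus assume that $M_K(q)\le1/2$.

Apply Lemma \ref{lem:BK} for maxima to the exponentials of the entries of the array. This gives
\[
\E\,\e^{q(\tilde x_1+\cdots+\tilde x_k)}\le\big(\E\,\e^{q\tilde x_1}\big)^k\le M_K(q)^k.
\]
Let $k\ge2$. If $\tilde x_k>0$, then $\e^{p\tilde x_k}\le\e^{q(\tilde x_1+\cdots+\tilde x_k)}$ because $kq\ge p$. Otherwise $\e^{p\tilde x_k}\le\e^{q\tilde x_k}$. Hence
\[
M_K(p)\le\E\,\e^{p\tilde x_1}+\sum_{k\ge2}M_K(q)^k+M_K(q)\le\E\,\e^{p\tilde x_1}+2M_K(q).
\]
The variables $(\xi_1\e^{\tilde x_1})^p$ are uniformly integrable, since $M_K(p')$ is bounded. Keeping only the first term of the sum in Theorem \ref{thm:rep}, we find
\[
\E\big(\tau^{m+n-1}Z_{m,n}^{\vec a}\big)^p\ge\Gamma(1+p)\big(M(p)-2M(q)\big).
\]
We conclude by letting $\vec a\to0$.
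\end{proof}

For upper bounds, an identity of a type introduced by Rains \cite{Rains} and developed in \cite{EJS,LS} is enough. We include the short argument.

\begin{proposition}\label{prop:upper}
Let $p_0<\theta$. For all $0<p\le p_0$ and $v\in\Z_{\ge0}^2$,
\[
\E Y(0,v)^p\le C\exp\Big(|v|\kappa(p)-cp\,\frac{y(v)^2}{|v|+2}\Big).
\]
\end{proposition}
\begin{proof}
Take $\tau=1$, as the general case follows by scaling, and let $0<u<\theta-p$. Add weights $U_i$ at $(i,0)$ and $V_j$ at $(0,j)$, which are inverse Gamma with parameters $\theta-u$ and $u+p$, and weight $1$ at the origin. Let $\widehat Z_{m,n}$ be the partition function from the origin to $(m,n)$. Changing the parameter of $U_1,\ldots,U_m$ to $\theta-u-p$ gives
\[
\E\widehat Z_{m,n}^p=\Big(\frac{\Gamma(\theta-u-p)}{\Gamma(\theta-u)}\Big)^m\,\E'\Big(\frac{\widehat Z_{m,n}}{\widehat Z_{m,0}}\Big)^p.
\]
Under $\E'$ the model is stationary. By \cite[Theorem 3.3]{Sep}, the last ratio is then a product of $n$ independent copies of $V_1$. Since $\widehat Z_{m,n}\ge U_1Y_{m,n}$, we obtain
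\[
\log\E Y_{m,n}^p\le(m-1)h(\theta-p-u)+nh(u),\qquad h(z)=\log\frac{\Gamma(z)}{\Gamma(z+p)}.
\]
At $z_0=\frac{\theta-p}2$ we have $h(z_0)=\kappa(p)$ and $-h'(z_0)\asymp p$, and $h''=O(p)$ near $z_0$. The choice $u=z_0-c\frac{m-n}{m+n}$, with $c$ small, gives the result.
\end{proof}

\section{The power law below the transition}\label{sec:Griffiths}

In this section $\tau<\tau_c$. By Proposition \ref{prop:upper}, for each $p\in(0,\lambda)$,
\begin{equation}\label{eq:decay}
\E Y(0,v)^p\le C\e^{-c|v|}.
\end{equation}
We first estimate the functions
\[
q(x)=\P\Big(\sup_vY(0,v)>\e^x\Big),\qquad\nu(x)=\sum_v\P\big(Y(0,v)>\e^x\big).
\]

\subsection{Large entries of the inverse}

Explore the layers in increasing order until a site $v$ with $Y(0,v)>\e^x$ appears. Since $Y(0,v')\ge Y(0,v)Y(v+e_1,v')$ and the later layers are independent, we have
\begin{equation}\label{eq:super}
q(x+x')\ge q(x)q(x').
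\end{equation}
With \eqref{eq:decay}, this gives $q(x)^k\le q(kx)\le C\e^{-pkx}$ for all $k$ and all $p<\lambda$. Consequently
\begin{equation}\label{eq:qupper}
q(x)\le\e^{-\lambda x},\qquad x\in\R.
\end{equation}

Two pairs $(u^1,v^1)$ and $(u^2,v^2)$ are said to \emph{overlap} if $t(u^1\vee u^2)\le t(v^1\wedge v^2)$, where $\vee$ and $\wedge$ act on each coordinate. If they do not overlap, their paths have no site in common, and $Y(u^1,v^1)$ and $Y(u^2,v^2)$ are independent. For $T\le\infty$, let
\[
\nu^*_T=\sup_{x\in\R}\ \e^{\lambda x}\sum_{|v|\le T}\P\big(Y(0,v)>\e^x\big).
\]
This is finite for $T<\infty$, since $\lambda<\theta$.

\begin{lemma}\label{lem:pair}
Let $\alpha,\beta\in\Z^2$, $x\in\R$, and $T\le\infty$. Then
\[
\sum_v\P\big(Y(0,v)\,Y(\alpha,v+\beta)>\e^{2x}\big)\le C\nu_T^*\,\e^{-c(|\alpha|+|\beta|)}\e^{-\lambda x},
\]
where the sum is over those $v\in\Z^2_{\ge0}$ with $|v|\le T$ for which $(0,v)$ and $(\alpha,v+\beta)$ overlap. For $\alpha=0$, the overlap condition can be dropped.
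\end{lemma}
\begin{proof}
Call the two pairs $(u^i,v^i)$, and set $t_1=t(u^1\vee u^2)$ and $t_2=t(v^1\wedge v^2)$. Let $P_i$ be the total weight of the paths from $u^i$ to layer $t_1$, with the weight of the last site omitted. Let $Q_i$ be the total weight of the paths from layer $t_2$ to $v^i$, with the weight of the first site omitted. Then
\[
\sqrt{Y(u^1,v^1)Y(u^2,v^2)}\le\Xi\,Y^*(U,v+V),\qquad\Xi=\sqrt{P_1P_2Q_1Q_2}.
\]
Here $U$ consists of at most $|\alpha|+2$ sites of layer $t_1$, and $v+V$ consists of at most $|\beta|+2$ sites of layer $t_2$. The sets $U,V$ and the law of $\Xi$ do not depend on $v$.

The variables $P_1,P_2,Q_1,Q_2$, and $Y^*(U,v+V)$ depend on disjoint sets of sites. The lengths of the paths in $P_1$ and $P_2$ add up to $|\alpha|$, and those in $Q_1$ and $Q_2$ add up to $|\beta|$. By \eqref{eq:decay} with $p=\lambda/2$, we get $\E\,\Xi^\lambda\le C\e^{-c(|\alpha|+|\beta|)}$. We condition on $\Xi$, take a union bound over $U\times V$, and sum over $v$. As $t_2-t_1\le T$, the result is at most $|U||V|\,\nu_T^*\,\E\,\Xi^\lambda\,\e^{-\lambda x}$.

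If $\alpha=0$ and both partition functions are nonzero, then $t_1=0\le t_2$, so the pairs overlap.
\end{proof}

\begin{proposition}\label{prop:tail}
We have $\nu^*_\infty<\infty$, and for $x\ge0$,
\[
c\,\e^{-\lambda x}\le q(x)\le\P\big(Y(\{0\},\Z^2)>\e^x\big)\le C\e^{-\lambda x}.
\]
\end{proposition}
\begin{proof}
Fix $d\in\mathbb N$. In each coset of $d\Z^2$, the number $\mathcal N$ of sites with $|v|\le T$ and $Y(0,v)>\e^x$ satisfies $\mathcal N\le1_{\mathcal N\ge1}+\mathcal N(\mathcal N-1)$. Summing over the cosets and using Lemma \ref{lem:pair} with $\alpha=0$, we obtain
\begin{equation}\label{eq:coset}
\sum_{|v|\le T}\P\big(Y(0,v)>\e^x\big)\le d^2q(x)+C\e^{-cd}\nu_T^*\,\e^{-\lambda x}.
\end{equation}
For a large fixed $d$, \eqref{eq:qupper} gives $\nu_T^*\le d^2+\nu_T^*/2$. Hence $\nu^*_\infty\le2d^2$.

For the upper bound, let $v^*$ be a maximizer of $Y(0,\cdot)$, which exists by \eqref{eq:decay}. If $Y(\{0\},\Z^2)$ exceeds $\e^x\sum_\beta\e^{-\epsilon|\beta|}$, then $Y(0,v^*)\ge Y(0,v^*+\beta)>\e^{x-\epsilon|\beta|}$ for some $\beta$. By Lemma \ref{lem:pair}, this has probability at most $C\e^{-\lambda x}\sum_\beta\e^{(\lambda\epsilon-c)|\beta|}$. The sum is finite for small $\epsilon$.

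For the lower bound, we apply Proposition \ref{prop:lower} with exponents $p=\lambda-\epsilon$ and $\lambda/2$. By \eqref{eq:Xbound}, there is an $n_0\ge\max\{2,4/\lambda\}$ such that $|\mu_{m,n}(\lambda/2)|\le C\e^{-c(m+n)}<1/2$ for $m,n\ge n_0$. Summing the geometric series in \eqref{def:mu} gives
\[
\sum_{m>n\ge n_0}\mu_{m,n}(p)=\frac{\tau^{-p}}{4\pi p}\int_\R\left(\frac{|X_p|^{2n_0}}{|1-X_p|^2}-\frac{|X_p|^{2n_0}}{1-|X_p|^2}\right)\d\eta.
\]
Since $X_\lambda(0)=1$, we have $|1-X_p(\eta)|\le C(\epsilon+|\eta|)$, so the first term contributes at least $c/\epsilon$. By \eqref{eq:Xbound} and $\kappa'(\lambda)>0$, the second term contributes $O(\epsilon^{-1/2})$. For small $\epsilon$ we therefore have
\[
\frac c\epsilon\le\sum_v\E Y(0,v)^p=p\int_\R\e^{px}\nu(x)\,\d x.
\]
The part $x<0$ of the last expression is at most $\sum_v\E Y(0,v)^{\lambda/2}<\infty$. For $x>0$ we insert \eqref{eq:coset} with $T=\infty$ and $d$ sufficiently large. With $r(x)=\e^{\lambda x}q(x)\in(0,1]$, this gives
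\[
\int_0^\infty\e^{-\epsilon x}r(x)\,\d x\ge\frac c\epsilon\qquad\text{for all small }\epsilon.
\]
Take $\epsilon=C_0/X$ with $C_0$ large. Since $r\le1$, we find $\int_0^Xr(x)\d x\ge cX$ for all large $X$.

Now $r(\lfloor x\rfloor)\ge\e^{-\lambda}r(x)$. So for some $c_1\in(0,r(1)]$, the set $\{k\in\mathbb N:r(k)\ge c_1\}$ contains $1$ and has positive lower density. By Schnirelmann's theorem, there is an $h$ such that every positive integer is a sum of at most $h$ elements of such a set. Then \eqref{eq:super} gives $r(k)\ge c_1^h$ for all $k\in\mathbb N$. The monotonicity of $q$ completes the proof.
\end{proof}

\subsection{Counting singular values}

\begin{proof}[Proof of Theorem \ref{thm:DOS}, part 2]
In the nonnegative matrix $\tau A_L^{-1}$, replace by zeros every row and every column whose sum exceeds $\e^x$. By the Schur test, what remains has norm at most $\e^x$. The rank of the change is at most the number of these rows and columns. By Proposition \ref{prop:tail} and reflection symmetry, its expectation is at most $CL^2\e^{-\lambda x}$. Thus $N(E)\le C\e^{-\lambda x}$ for $E<\tau\e^{-x}$, which is the upper bound.

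For the lower bound, let $x$ be large and $R=\lceil x^2\rceil$. Let $\mathcal N$ be the number of pairs $(u,v)$ with $u\in\Lambda_R$, $|v-u|\le R$, and $Y(u,v)>\e^x$. Proposition \ref{prop:tail} and \eqref{eq:decay} give $\E\mathcal N\asymp R^2\e^{-\lambda x}$. Lemma \ref{lem:pair} and the independence of non-overlapping pairs give $\E\mathcal N^2\le CR^2\e^{-\lambda x}+(\E\mathcal N)^2$. Hence
\begin{equation}\label{eq:box}
\P(\mathcal N\ge1)\ge cR^2\e^{-\lambda x}.
\end{equation}
For such a pair, set $\varphi=Y(u,\cdot)1_{\Lambda_{3R}}$, so that $\|\varphi\|\ge\e^x$. The function $A\varphi/\tau$ equals $\delta_u$ on $\Lambda_{3R}$. Outside $\Lambda_{3R}$, its $\ell^1$ norm is at most twice the sum of $Y(u,z)$ over the top and right sides of $\Lambda_{3R}$. By \eqref{eq:decay}, this sum is at most $1$ for all $u\in\Lambda_R$, except with probability $C\e^{-cR}$.

With probability at least $cR^2\e^{-\lambda x}$, there is thus a function with $\|A\varphi\|\le3\tau\e^{-x}\|\varphi\|$ such that $\varphi$ and $A\varphi$ are supported in $\Lambda_{3R+1}$. Functions obtained from disjoint translates of this square are orthogonal, and so are their images. The min-max principle gives $N(3\tau\e^{-x})\ge c\,\e^{-\lambda x}$.
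\end{proof}

\section{The singularity at the transition}\label{sec:critical}

In this section $\tau=\tau_c$, so that $\kappa(p)=O(p^3)$. We use the Tracy-Widom limit \cite[Theorem 1.2]{BCD1} in the following form, which results from expanding the smooth and concave limit shape around the diagonal. There is a constant $\gamma\ge0$ such that, if $m,n\to\infty$ and $(m-n)/n^{2/3}\to\zeta$, then
\begin{equation}\label{eq:TW}
n^{-1/3}\log Y_{m,n}\longrightarrow\sigma\chi-\gamma\zeta^2\qquad\text{in distribution},
\end{equation}
where $\chi$ has the GUE Tracy-Widom law. We also need the fact that $\E\chi<0$, see \cite[Appendix A]{BGHH}. This fact is used in \cite{BGHH} to bound the weight of many disjoint geodesics, and it plays a similar role here.

\subsection{Estimates for blocks}

Fix a large integer $\ell$. The $i$-th \emph{slab} is the set $i\ell\le t(v)<(i+1)\ell$. It is divided into \emph{tiles} $B_{i,j}$ by the conditions $j\ell^{2/3}\le y(v)<(j+1)\ell^{2/3}$. The next two lemmas rest on the usual device of prolonging paths to fixed endpoints.

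\begin{lemma}\label{lem:tile}
Let $i\le i'$. Choose $u_0$ in layer $(i-1)\ell$ with $|y(u_0)-j\ell^{2/3}|\le1$, and $v_0$ in layer $(i'+2)\ell$ with $|y(v_0)-j'\ell^{2/3}|\le1$. For large $\ell$ and all $p>0$,
\begin{equation}\label{eq:maximal}
\E Y^*(B_{i,j},B_{i',j'})^p\le4\e^{Cp\ell^{1/3}}\,\E Y(u_0,v_0)^p.
\end{equation}
In particular, if $s\in(0,1]$ is fixed, $p=s\ell^{-1/3}$, and $i'-i\le1$, then
\begin{equation}\label{eq:tile}
\E Y(B_{i,j},B_{i',j'})^p\le C\e^{-c(j-j')^2}.
\end{equation}
\end{lemma}
\begin{proof}
Write $B,B'$ for the two tiles. By \eqref{eq:TW}, there is a $C$ such that $Y(v+e_1,v_0)\ge\e^{-C\ell^{1/3}}$ with probability at least $1/2$, uniformly in $v\in B'$. Stop at the first layer which contains a site $v\in B'$ with $Y^*(B,\{v\})>z$. The later layers are independent, so
\[
\P\big(Y^*(B,B')>z\big)\le2\,\P\big(Y^*(B,\{v_0\})>z\e^{-C\ell^{1/3}}\big).
\]
The same argument, with the layers explored in decreasing order, replaces $B$ by $\{u_0\}$. Integration over $z$ gives \eqref{eq:maximal}. For \eqref{eq:tile}, we use Proposition \ref{prop:upper} and $(|B||B'|)^p\to1$.
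\end{proof}

Given $\delta>0$, we divide the first and the last layer of a slab into \emph{windows} $I_k$ and $I_k'$, respectively, by the conditions $k\delta\ell^{2/3}\le y(v)<(k+1)\delta\ell^{2/3}$.

\begin{lemma}\label{lem:window}
There exist $s,\delta,\epsilon\in(0,1)$ and a summable sequence $(\rho_j)_{j\in\Z}$ in $(0,1)$ such that for large $\ell$ and all $k,j$,
\[
r_j^{-p}\,\E Y(I_k,I'_{k+j})^p\le\rho_j,\qquad\text{where}\quad p=s\ell^{-1/3},\quad r_j=\frac{\e^{-\epsilon\ell^{1/3}}}{(1+|j|)^2}.
\]
\end{lemma}
\begin{proof}
Since $\E\chi<0$, we can fix $s$ such that $\E\exp(2^{-1/3}s\sigma\chi)<1$. Choose a site $u_0$ which lies $\lceil\delta^{3/2}\ell\rceil$ layers before $I_k$, and whose $y$-coordinate is within $1$ of the centre of $I_k$. Choose $v_0$ after $I'_{k+j}$ in the same way. The maximizing pair in $Y^*(I_k,I'_{k+j})$ depends only on the slab, so
\[
\E Y(u_0,v_0)^p\ge\min_{u\in I_k}\E Y(u_0,u-e_1)^p\cdot\E Y^*(I_k,I'_{k+j})^p\cdot\min_{v\in I'_{k+j}}\E Y(v+e_1,v_0)^p.
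\]
By \eqref{eq:TW} and Fatou's lemma, both minima have lower limit at least $\E\exp\big(s\delta^{1/2}(2^{-1/3}\sigma\chi-C)\big)$ as $\ell\to\infty$. This bound tends to $1$ as $\delta\to0$. By Proposition \ref{prop:upper}, the variables $Y(u_0,v_0)^p$ are bounded in $L^2$. So for fixed $j$, the upper limit of the left hand side is at most $\E\exp\big((\frac12+\delta^{3/2})^{1/3}s\sigma\chi\big)$.

We can therefore fix $\delta$ and $\rho<1$ such that $\limsup_\ell\sup_k\E Y(I_k,I'_{k+j})^p\le\rho$ for every $j$. Here we used again that $(|I_k||I'_{k+j}|)^p\to1$. Now choose $\epsilon$ with $\e^{s\epsilon}\rho<1$, and note that $r_j^{-p}=\e^{s\epsilon}(1+|j|)^{2p}$. This settles any finite set of values of $j$. For large $|j|$, \eqref{eq:tile} gives the bound $C(1+|j|)^2\e^{-cj^2}$, which is summable and smaller than $1/2$.
\end{proof}

The following lemma turns a moment bound into a bound on the number of large singular values. It does not involve the size of the matrix.

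\begin{lemma}\label{lem:rank}
Let $U,V$ be finite, $0<p\le1$, and $r>0$. Suppose that $\rho=r^{-p}\E Y(U,V)^p<1$. Then $(Y(u,v))_{u\in U,v\in V}$ is the sum of a matrix of norm at most $r$ and a matrix whose expected rank is at most $\rho/(1-\rho)$.
\end{lemma}
\begin{proof}
Let $s_1\ge s_2\ge\cdots$ be the singular values. The product $s_1\cdots s_k$ is the norm of the $k$-th exterior power, so it is at most the sum of the absolute values of all $k\times k$ minors. By the Lindstr\"om-Gessel-Viennot lemma, used as in \cite{KV2}, this sum is at most the total weight of the $k$-tuples of disjoint paths from $U$ to $V$. Lemma \ref{lem:BK} gives $\E(s_1\cdots s_k)^p\le(\E Y(U,V)^p)^k$. Hence $\P(s_k>r)\le\rho^k$. We split the singular value decomposition at $r$ and sum over $k$.
\end{proof}

\subsection{Counting singular values}

\begin{proof}[Proof of Theorem \ref{thm:DOS}, part 1, upper bound]
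Write $A_L/\tau=G^{-1}-V$, where $V$ contains the hopping terms from the last layer of each slab to the first layer of the next. Then $\|V\|\le2$. The matrix $G$ is block diagonal, with entries $Y(u,v)$ for $u,v$ in the same slab. Let $T$ be the part of $G$ which goes from the first to the last layer of each slab. Since $VGV=VTV$, the finite Neumann series gives
\begin{equation}\label{eq:resolvent}
\tau A_L^{-1}=G+G(I-VT)^{-1}VG.
\end{equation}

Apply Lemma \ref{lem:rank} to each block of $T$ from $I_k$ to $I'_{k+j}$, with the threshold $r_j$ of Lemma \ref{lem:window}. For fixed $j$, different blocks occupy different rows and different columns. The number of windows meeting $\Lambda_L$ is $O(L^2\ell^{-5/3})$ as $L\to\infty$. We obtain a matrix $T'$ with
\[
\|T'\|\le\sum_jr_j\le\frac14,\qquad\E\operatorname{rank}(T-T')\le CL^2\ell^{-5/3}\sum_j\frac{\rho_j}{1-\rho_j}\le CL^2\ell^{-5/3}.
\]
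Similarly, apply Lemma \ref{lem:rank} to the blocks of $G$ from $B_{i,k}$ to $B_{i,k+j}$, with $p=\ell^{-1/3}$ and threshold $\e^{C_1\ell^{1/3}}(1+|j|)^{-2}$. By \eqref{eq:tile}, the corresponding values of $\rho$ are at most $C\e^{-C_1}(1+|j|)^2\e^{-cj^2}$. This is below $1/2$ if $C_1$ is large. We obtain $G'$ with
\[
\|G'\|\le3\e^{C_1\ell^{1/3}},\qquad\E\operatorname{rank}(G-G')\le CL^2\ell^{-5/3}.
\]

Replace $G,T$ by $G',T'$ in \eqref{eq:resolvent}. Since $\|VT'\|\le1/2$, the resulting matrix has norm at most $\e^{3C_1\ell^{1/3}}$. It differs from $\tau A_L^{-1}$ by a matrix of rank at most $3\operatorname{rank}(G-G')+\operatorname{rank}(T-T')$. Hence $N(E)\le C\ell^{-5/3}$ for $E<\tau\e^{-3C_1\ell^{1/3}}$, which proves the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DOS}, part 1, lower bound]
We show that $Y(0,\cdot)$ grows across slab $0$ and decays across slab $1$ with probability bounded below. Let $I_k,I'_k$ be the windows of slab $1$, and let $p,\epsilon,r_j,\rho_j$ be as in Lemma \ref{lem:window}. Put
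\[
f_k=\sum_{v\in I_k}\big(Y(0,v-e_1)+Y(0,v-e_2)\big),\qquad I'=\bigcup_kI'_k,
\]
so that $Y(\{0\},I')\le\sum_kf_kY(I_k,I')$. By \eqref{eq:tile}, $\E f_k^p\le C\e^{-ck^2}$ and $\E Y(I_k,I')^p\le C$. Let $v_1$ be a site of layer $\ell-1$ with $|y(v_1)|\le1$. For a large constant $k_0$, define
\begin{align*}
\mathcal E_0&=\big\{Y(0,v_1)\ge\e^{\ell^{1/3}}\big\}\cap\bigcap_{|k|\ge k_0}\big\{f_k\le\e^{-2|k|\ell^{1/3}}\big\},\\
\mathcal E_1&=\bigcap_{|k|<k_0,\ j\in\Z}\big\{Y(I_k,I'_{k+j})\le r_j\big\}\cap\bigcap_{|k|\ge k_0}\big\{Y(I_k,I')\le\e^{|k|\ell^{1/3}}\big\}.
\end{align*}
By \eqref{eq:TW} and Markov's inequality, $\P(\mathcal E_0)\ge c$ if $k_0$ is large. The events defining $\mathcal E_1$ are decreasing in the weights $\omega_v$, so the Harris inequality gives
\[
\P(\mathcal E_1)\ge\prod_j(1-\rho_j)^{2k_0}\prod_{|k|\ge k_0}\big(1-C\e^{-s|k|}\big)>0.
\]
The two events depend on different slabs. Thus $\P(\mathcal E_0\cap\mathcal E_1)\ge c_0>0$, uniformly for large $\ell$.

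Let $\Omega=\{v:0\le t(v)<2\ell,\ |y(v)|\le M\ell^{2/3}\}$, with $M>k_0$. Let $\partial$ be the set of sites in slabs $0$ and $1$ for which $|y(v)|$ is within $1$ of $M\ell^{2/3}$. By \eqref{eq:tile}, we can fix $M$ such that $\P(Y(\{0\},\partial)>1)\le c_0/2$. The function $\varphi=Y(0,\cdot)1_\Omega$ satisfies
\[
\|A\varphi\|/\tau\le1+2Y(\{0\},\partial)+2Y(\{0\},I').
\]
On $\mathcal E_0\cap\mathcal E_1$ we have $\|\varphi\|\ge\e^{\ell^{1/3}}$. Also $f_k\le C\ell\|\varphi\|$ for $|k|<k_0$, and therefore
\[
Y(\{0\},I')\le C\ell\,\e^{-\epsilon\ell^{1/3}}\|\varphi\|+1.
\]
With probability at least $c_0/2$, we thus have $\|A\varphi\|\le\e^{-\epsilon\ell^{1/3}/2}\|\varphi\|$. As $L\to\infty$, the square $\Lambda_L$ contains $cL^2\ell^{-5/3}$ translates of $\Omega$ at mutual distances greater than $2$. The min-max principle gives $N(\e^{-\epsilon\ell^{1/3}/2})\ge c\ell^{-5/3}$.
\end{proof}

\section{Smallest eigenvalue and maximal free energy}\label{sec:finite}

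We now prove Theorem \ref{thm:finite}. Since $\tau/E_L=\|\tau A_L^{-1}\|$, we have
\begin{equation}\label{eq:FE}
\e^{F_L}\le\tau/E_L\le L^2\e^{F_L}.
\end{equation}

\paragraph{Below the transition.}
Let $x=\frac2\lambda\log L+z$, with $z$ fixed. The Schur test and Proposition \ref{prop:tail} give
\[
\P(\tau/E_L>\e^x)\le CL^2\e^{-\lambda x}=C\e^{-\lambda z}.
\]
On the other hand, we can apply \eqref{eq:box} in $cL^2/R^2$ disjoint translates of $\Lambda_{2R}$, which are independent. This gives $\P(F_L\le x)\le\exp(-c\,\e^{-\lambda z})$ for large $L$. Together with the first inequality in \eqref{eq:FE}, this proves part 2.

\paragraph{At the transition: upper bound.}
By \eqref{eq:FE}, it is enough to consider $F_L$. Use tiles with $\ell=\lfloor L/\log L\rfloor$, and let $p=s(L^{-1}\log L)^{1/3}$ with $s>0$ fixed. There are $L^{1/3+o(1)}$ tiles which meet $\Lambda_L$. For each such tile $B$, \eqref{eq:maximal}, Proposition \ref{prop:upper}, and \eqref{eq:Taylor} give
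\[
\sum_{B'\cap\Lambda_L\ne\emptyset}\E Y^*(B,B')^p\le C\log L\cdot\e^{(2L+4\ell)\kappa(p)}\sum_{j\in\Z}\e^{-cj^2/\log L}=L^{\sigma^3s^3/12+o(1)}.
\]
By Markov's inequality with $s=2(z/\sigma^3)^{1/2}$,
\[
\P\big(F_L>zL^{1/3}(\log L)^{2/3}\big)\le L^{\frac13-\frac43(z/\sigma)^{3/2}+o(1)}.
\]
This tends to $0$ for $z>4^{-2/3}\sigma$.

\paragraph{At the transition: lower bound.}
Let $\epsilon>0$ be small. Since $\P(\chi>z)=\exp(-(\frac43+o(1))z^{3/2})$ as $z\to\infty$, we can fix $z$ such that $\P(\chi>z)>2\pi_0$, where $\pi_0=\exp(-\frac43(1+\epsilon)z^{3/2})$.

Consider the paths in $Y_{n,n}$ which leave the strip $|y|\le Mn^{2/3}$. Split them at the site where they first leave it, and apply \eqref{eq:tile} to both parts. This shows that their total weight is at most $2$, except with probability $C\e^{-cM^2}$. By \eqref{eq:TW}, we can fix $M$ such that, for large $n$, the paths inside the strip have total weight at least $\e^{\sigma zn^{1/3}}$ with probability at least $\pi_0$.

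Let $k=\lfloor(1-2\epsilon)\log L/(4z^{3/2})\rfloor$ and $n=\lfloor(1-\epsilon)L/k\rfloor$. Form a chain of $k$ squares of side $n$, each starting at the right neighbour of the last site of the previous one. The event above occurs in all $k$ squares with probability at least $\pi_0^k\ge L^{-(1-\epsilon)/3}$. The square $\Lambda_L$ contains at least $cL^{1/3}$ vertical translates of this chain whose strips are disjoint, and these are independent. With probability tending to $1$, one of them succeeds, and then
\[
F_L\ge k\sigma zn^{1/3}=\big(1-O(\epsilon)-o(1)\big)\,4^{-2/3}\sigma L^{1/3}(\log L)^{2/3}.
\]
This proves part 1 of Theorem \ref{thm:finite}.\qed

\end{document}
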